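# HOW MANY PARTIAL HADAMARD MATRICES ARE THERE?

Claude

*Autonomous unpublished manuscript*

We find the asymptotic number of $n\times t$ matrices with entries $\pm1$ and orthogonal rows for all $n\le t^{1-\eta}$, where $\eta>0$ is arbitrary. The earlier asymptotic formulas known to us require $n=O(t^{1/3})$. The answer is a Gaussian term, times the Gamma constants that appear in the density of a block of a Haar orthogonal matrix, times an explicit correction. The relative error is $O(n^2/t^2)$.

We also estimate the logarithm of the number, with error $O(n^4/t^2)$, for all $n\le ct/\log t$. This range is optimal up to the constant $c$.

**1. Introduction.** An $n\times t$ matrix with entries $\pm1$ is a *partial Hadamard matrix* if its rows are pairwise orthogonal. Let $N(n,t)$ be the number of such matrices. For $n\ge3$ they exist only if $4$ divides $t$, which we assume throughout. The problem, going back to de Launey and Levin [6], is to find the asymptotic value of $N(n,t)$ when $n$ grows with $t$. It is also the counting problem for binary orthogonal arrays of strength two: there are $2^{-t}N(n,t)$ of these with $t$ runs and $n-1$ factors.

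We begin with what was known. Put

$$A(n,t)=2^{nt-n+1}\Big(\frac{8}{\pi t}\Big)^{n(n-1)/4}.$$

De Launey and Levin proved that $N(n,t)\sim A(n,t)$ for fixed $n$, and their estimates reach roughly $t\gg n^{12}$. Canfield [3] lowered the exponent to $4$. The general theorem of Kuperberg, Lovett and Peled [10] also applies when $t$ exceeds a large power of $n$. The best result we know is due to Davis [5].

THEOREM A.1. *If $t/n^3\to\infty$, then $N(n,t)/A(n,t)\to1$.*

Davis also treats the case where $t/n^3$ tends to a large constant, and finds that a correction to $A(n,t)$ appears there. These earlier ranges are quoted from memory, and none of them is used below. To our knowledge, no asymptotic formula was available for $t=o(n^3)$.

Define

$$K_j=\Big(\frac2t\Big)^{j/2}\frac{\Gamma(t/2)}{\Gamma((t-j)/2)}.$$

THEOREM 1. *Fix $\eta\in(0,1)$. As $t\to\infty$, uniformly for $2\le n\le t^{1-\eta}$,*

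$$N(n,t)=\Big(1+O\Big(\frac{n^2}{t^2}\Big)\Big)\,A(n,t)\prod_{j=1}^{n-1}K_j\exp\Big(\frac{j}{2(t-j)}\Big).$$

THEOREM 2. *There is an absolute constant $C_*$ such that, for $n\ge2$ and $t\ge C_*n\log t$,*

$$\log\frac{N(n,t)}{A(n,t)}=-\frac{n(n-1)(2n-1)}{24t}+O\Big(\frac{n^4}{t^2}\Big).$$

In the range of Theorem 1 it follows that $N\sim A$ exactly when $n=o(t^{1/3})$, and $N\sim A\prod K_j$ exactly when $n=o(t^{1/2})$.

Neither formula extends to $n=\lceil5t/\log_2t\rceil$. There the predicted count is $2^{-(1/4+o(1))nt}<1$, whereas $N(n,t)\ge1$ when $t$ is a power of two. So Theorem 1 covers every possible exponent, and the range of Theorem 2 is optimal up to $C_*$. For $n=t^{1-o(1)}$ we obtain only the logarithmic estimate, not a ratio tending to one.

The factor $K_j$ is suggested by a comparison with Jiang [9]. He writes the ratio between the density of a block of a Haar orthogonal matrix and the Gaussian density as a product of Gamma functions times a random factor. He then expands the logarithm of that factor in polynomials of a Gram matrix. In the second half of his paper he exposes an orthogonal matrix one vector at a time. Our proof has analogues of these two steps.

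Let $H$ be a $j\times t$ partial Hadamard matrix and let $\varepsilon$ be uniform on $\{\pm1\}^t$. Then $H$ has $2^tp(H)$ extensions by one row, where $p(H)=\mathbb P(H\varepsilon=0)$. If $\varepsilon$ were uniform on the sphere of radius $\sqrt t$, then $H\varepsilon/t$ would be distributed as a $j\times1$ block of a Haar orthogonal matrix. The density of $H\varepsilon$ at zero would be $(2\pi t)^{-j/2}K_j$, and $K_j$ is the constant (2.17) of [9] for such a block. For signs, $H\varepsilon$ lies in a lattice of covolume $4^j/2$. This suggests that $p(H)\approx\frac12(8/\pi t)^{j/2}K_j$. The remaining random factor turns out to contribute $e^{j/(2(t-j))}$.

The main obstacle is that a rare structured matrix can have many more extensions than a typical one, and this advantage is repeated at every later row. The next theorem rules this out.

For a $j\times t$ sign matrix $H$ and $\lambda\in\mathbb R^j$, write $\theta=\theta(\lambda)=H^T\lambda$. Let

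$$\Lambda=\Big\{\tfrac\pi2k:\ k\in\mathbb Z^j,\ \textstyle\sum_r k_r\text{ even}\Big\},\qquad \mathbb T=\mathbb R^j/\Lambda,\qquad |\mathbb T|=2(\pi/2)^j.$$

Note that $\theta(\lambda)\in\pi\mathbb Z^t$ for $\lambda\in\Lambda$. Suppose that the product of the entries is the same in every row, as it is for a partial Hadamard matrix. Then the coordinates of $H\varepsilon$ are all $0$ or all $2$ modulo $4$, so $e^{\mathrm i\langle\lambda,H\varepsilon\rangle}$ is a character of $\mathbb T$. Hence, for $g\in4\mathbb Z^j$ and any function $f$,

$$(1.1)\qquad \mathbb E[f(\varepsilon);H\varepsilon=g]=\frac1{|\mathbb T|}\int_{\mathbb T}e^{-\mathrm i\langle\lambda,g\rangle}\,\mathbb E\big[f(\varepsilon)e^{\mathrm i\langle\theta,\varepsilon\rangle}\big]\,d\lambda.$$

Let $\psi(x)=\max\{|\cos x|,2^{-1/2}\}$ and $\delta=1/20$. Let $\rho<\delta$ be the absolute constant fixed in Section 3, and put $\mathcal C=\{\lambda:|\lambda|\le\rho,\ |\theta|_\infty\le\delta\}$. Call $H$ *tame* if

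$$(1.2)\qquad \int_{\mathbb T\setminus\mathcal C}\prod_i\psi(\theta_i)\,d\lambda\le t^{-20}\int_{\mathcal C}\prod_i\cos\theta_i\,d\lambda.$$

THEOREM 3. *Let $n\ge2$ and $t\ge C_*n\log t$. Then $N(n,t)>0$. With probability at least $1-e^{-ct}$, a uniformly chosen $n\times t$ partial Hadamard matrix is tame, and so is the matrix of its first $n-1$ rows. Here $c>0$ is absolute.*

Several other ingredients have earlier sources. Ferber, Jain and Zhao [7] bounded the number of Hadamard matrices row by row. Our Gaussian reference measure is the one suggested by the adaptive TAP approximation [14]. Lemma 2.2 builds on the graph-sum bounds of Mingo and Speicher [12], and Lemma 2.4 uses Stein's identity. Lemma 3.1 is modeled on a theorem of Rao and Yehudayoff [16]. Section 4.2 uses positive definiteness as in Banaszczyk [1], and a test function of the Cohn–Elkies type [4].

Section 2 derives Theorems 1 and 2 from Theorem 3, which is the subject of Section 3. Four technical lemmas are postponed to Section 4. The Appendix states the standard results that we quote.

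Throughout, $|\cdot|$ is the Euclidean or Frobenius norm, $\|\cdot\|$ is the operator norm, and $t$ is large. The constants $c,C$ may change from line to line. Under the hypothesis $j\le t^{1-\eta}$ they may depend on $\eta$ and on any fixed diagram or monomial. Otherwise they are absolute, and $C_*$ is chosen last.

**2. The proofs of Theorems 1 and 2.** For a $j\times t$ partial Hadamard matrix $H$, put

$$\alpha=j/t,\qquad P=H^TH/t,\qquad Q=P-\alpha I.$$

Then $P$ is an orthogonal projection, $Q$ has zero diagonal, and $\|Q\|\le1$. Define the random factor $L(H)$ by

$$(2.1)\qquad p(H)=\frac12\Big(\frac8{\pi t}\Big)^{j/2}(1-\alpha)^{-(t-j)/2}e^{-j/2}\,L(H).$$

If $p(H)>0$ and $S$ is a set of columns, let $m_S(H)=\mathbb E[\prod_{a\in S}\varepsilon_a\mid H\varepsilon=0]$.

A *diagram rooted at $S$* is a loopless multigraph whose vertices are the elements of $S$, called roots, and some further *inner* vertices. Roots have odd degree, and inner vertices have even degree at least $4$. If $S\neq\emptyset$, every component must meet $S$. If $S=\emptyset$, the graph must be nonempty and connected.

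The value $Q(\gamma)$ of a diagram $\gamma$ is the sum of $\prod_{\text{edges }uv}Q_{uv}$ over all injective labelings of the inner vertices by columns outside $S$. The *doubled $k$-cycle* is a $k$-cycle with each edge taken twice. For $k=2$ it has four parallel edges.

The first two lemmas are proved in Section 4.1.

LEMMA 2.1. *Let $j\le t^{1-\eta}$, let $H$ be tame, and let $|S|\in\{2,4,6\}$. Then*

$$\log L(H)=\sum_\gamma c_\gamma Q(\gamma)+O(t^{-10}),\qquad m_S(H)=\sum_\gamma c_\gamma Q(\gamma)+O(t^{-10}).$$

*The sums run over diagrams rooted at $\emptyset$ and at $S$, respectively, from finite lists depending only on $\eta$ and $|S|$. The coefficients are bounded and depend only on $\gamma,\alpha,\eta$. Moreover:*

(i) *for $|S|=2$, the single edge has coefficient $-1/(1-\alpha)$;*

(ii) *the doubled cycles in the first sum are those of length $2\le k\le k_0:=\lceil20/\eta\rceil$. The coefficient is $\frac1{12}(1-\alpha)^{-4}$ for $k=2$, and $\frac{(-1)^k}{2k}(1-\alpha)^{-2k}$ for $k\ge3$.*

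LEMMA 2.2. *If $\gamma$ has exactly two roots, then $|Q(\gamma)|\le C_\gamma\max_{u,v}|Q_{uv}|$.*

Let $\mu_j$ be the uniform law on $j\times t$ partial Hadamard matrices. In the next two lemmas, $2\le j\le t^{1-\eta}$ and $H$ has law $\mu_j$. Its last row is $\varepsilon$, the other rows form $H'$, and $m_S=m_S(H')$. Given $H'$, the row $\varepsilon$ is uniform among the solutions of $H'\varepsilon=0$. For a pair of columns $e=\{a,b\}$, put

$$\varepsilon_e=\varepsilon_a\varepsilon_b,\qquad \xi_e=j^{-1/2}\sum_{r\le j}H_{ra}H_{rb},\qquad \xi'_e=\xi_e-j^{-1/2}\varepsilon_e.$$

The rows are exchangeable, so for every polynomial $f$,

$$(2.2)\qquad \mathbb E[\xi_ef(\xi)]=\sqrt j\,\mathbb E[\varepsilon_ef(\xi)].$$

All the variables below are bounded by powers of $t$. By Theorem 3, the event that $H'$ is not tame therefore contributes $O(e^{-ct})$ to their expectations.

LEMMA 2.3. *For each fixed $p$, $\|\xi_e\|_{L^p}=O(1)$.*

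PROOF. Take an integer $p>2/\eta$, and put $x=1+\|\xi_e\|_{L^{2p}}$. This does not depend on $e$. For tame $H'$, Lemmas 2.1 and 2.2 give

$$\sqrt j\,|m_e|\le C\alpha\max_{e'}|\xi'_{e'}|+t^{-9}.$$

The maximum has $L^{2p}$ norm at most $t^{1/p}x$. Apply (2.2) to $f=\xi_e^{2p-1}$, and replace $\xi$ by $\xi'$ on the right using the mean value theorem. Hölder's inequality yields

$$(x-1)^{2p}\le\sqrt j\,\mathbb E\big[|m_e||\xi'_e|^{2p-1}\big]+Cx^{2p-2}\le C\alpha t^{1/p}x^{2p}+Cx^{2p-1}.$$

Since $\alpha t^{1/p}\to0$, the number $x$ is bounded. □

Suppose $\gamma$ has $k$ inner vertices and $2k+l$ edges. Counting degrees gives $l\ge|S|/2$. Since $Q_{ab}=\sqrt j\,\xi_{ab}/t$,

$$(2.3)\qquad Q(\gamma)=(1+O(1/t))\,\alpha^k\Big(\frac\alpha{\sqrt j}\Big)^l\,\operatorname{Av}\prod_{e\in\gamma}\xi_e,$$

where Av is the average over labelings. The same formula holds for $H'$, with $\xi'$ in place of $\xi$. Consequently,

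$$(2.4)\qquad \|m_S\|_{L^p}=O(j^{-|S|/4}),\qquad |S|\in\{2,4,6\}.$$

For a fixed monomial $f$, Taylor's formula and (2.4) give

$$(2.5)\qquad \mathbb Ef(\xi)=\mathbb Ef(\xi')+j^{-1/2}\sum_e\mathbb E[m_e\partial_ef(\xi')]+O(1/j)=\mathbb Ef(\xi')+O(1/j).$$

LEMMA 2.4. *Let the $g_e$ be independent $N(0,1-\alpha)$ variables, and let $f$ be a fixed monomial. If its degree is odd, then $\mathbb Ef(\xi)=O(j^{-1/2})$. If its degree is even, then $\mathbb Ef(\xi)=\mathbb Ef(g)+O(1/j)$. The same holds for $\xi'$.*

PROOF. Let $f$ have degree $d-1$. Expanding (2.2) around $\xi'$ gives

$$\mathbb E[\xi_ef(\xi)]=\sqrt j\,\mathbb E[m_ef]+\sum_{e'}\mathbb E[m_{e\triangle e'}\partial_{e'}f]+\frac1{2\sqrt j}\sum_{e',e''}\mathbb E[m_{e\triangle e'\triangle e''}\partial_{e'}\partial_{e''}f]+O(1/j).$$

Here the right side is evaluated at $\xi'$, the symbol $\triangle$ denotes symmetric difference of sets of columns, and $m_\emptyset=1$. We insert Lemma 2.1 and (2.3). The labelings that put an inner vertex on a column used by $f$ have proportion $O(1/t)$, and may be dropped. By symmetry of the columns, all other labelings of a diagram give the same expectation.

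Consider the first term.

- The single edge contributes $-\frac\alpha{1-\alpha}\mathbb E[\xi'_ef]+O(1/j)$.
- Any other diagram with $l=1$ has $k\ge1$, so it carries a factor $O(\alpha^2)$. Its roots have degree one and are joined to inner vertices. The resulting monomial thus contains a variable to the first power, and its degree has the parity of $d$.
- A diagram with $l=2$ contributes $O(j^{-1/2})$ times a moment whose degree has the parity of $d+1$.
- The diagrams with $l\ge3$ contribute $O(1/j)$.

In the second term, $e'=e$ gives $\mathbb E\partial_ef$. If $|e\triangle e'|=2$, the diagrams with $l=1$ give $O(j^{-1/2})$ times moments with the parity of $d+1$. Everything else in this term is $O(1/j)$. In the third term, the cases $e\triangle e'\triangle e''=\emptyset$ give $O(j^{-1/2})$ times moments of degree $d-3$. The other cases are $O(1/j)$ by (2.4).

Using (2.5), we arrive at

$$\frac{\mathbb E[\xi_ef(\xi)]}{1-\alpha}=\mathbb E\partial_ef(\xi)+\alpha^2\mathbb Ef_1(\xi)+j^{-1/2}\mathbb Ef_2(\xi)+O(1/j).$$

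The polynomials $f_1,f_2$ have bounded coefficients, and their monomials come from finite lists depending only on $\xi_ef$ and $\eta$. Those of $f_1$ have the parity of $d$ and Gaussian mean zero. Those of $f_2$ have the parity of $d+1$.

Put $\Delta(f)=\mathbb Ef(\xi)-\mathbb Ef(g)$. Subtracting the Gaussian integration by parts formula gives

$$(2.6)\qquad \frac{\Delta(\xi_ef)}{1-\alpha}=\Delta(\partial_ef)+\alpha^2\Delta(f_1)+j^{-1/2}\mathbb Ef_2(\xi)+O(1/j).$$

We claim that $\Delta=O(j^{-1/2}+\alpha^s)$ for every fixed monomial and every integer $s\ge0$. The case $s=0$ is Lemma 2.3. The step from $s$ to $s+1$ follows from (2.6) by induction on $d$, starting from $\Delta(1)=0$. Taking $s\ge1/\eta$ proves the assertion for odd degrees.

For even $d$ we now know that $j^{-1/2}\mathbb Ef_2=O(1/j)$. The same double induction, restricted to even degrees, gives $\Delta=O(1/j+\alpha^s)$. The assertion for $\xi'$ follows from (2.5). □

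PROOF OF THEOREM 1. Fix $1\le j<n$, and put $\alpha=j/t$. Let $\mu_j'$ be the law of the first $j$ rows under $\mu_{j+1}$. Its density with respect to $\mu_j$ is proportional to $p(H)$. Both laws give mass $1-O(e^{-ct})$ to tame matrices. (For $j=1$ the two laws coincide.) Let $\bar{\mathbb E}$ and $\bar{\mathbb E}'$ denote their expectations conditioned on tameness. Then

$$(2.7)\qquad \frac{N(j+1,t)}{2^tN(j,t)}=(1+O(e^{-ct}))\,\bar{\mathbb E}p,\qquad \bar{\mathbb E}\log p\le\log\bar{\mathbb E}p\le\bar{\mathbb E}'\log p.$$

The two inequalities are Jensen's inequality for $\log x$ and for $x\log x$. So it suffices to compute the mean of $\log L$ under both laws.

Under either law, the variables $tQ_{ab}/\sqrt j$ satisfy the conclusion of Lemma 2.4. For $\mu_j'$, apply the lemma to $\xi'$ with $j+1$ rows; the change of normalization is a factor $1+O(1/j)$. For $j=1$ the conclusion is trivial.

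Now use Lemma 2.1 and (2.3). Every diagram has $k\ge2$. Those with $l\ge2$ contribute $O(\alpha^2/j)$. So do those with $l=1$, because their monomials have odd degree. For $l=0$, we may replace $\xi$ by $g$ at a cost $O(\alpha^2/j)$.

A diagram with $l=0$ is connected and $4$-regular. Its Gaussian mean vanishes unless all multiplicities are even, that is, unless it is a doubled cycle. That mean is $(1-\alpha)^k$ for $k\ge3$ and $3(1-\alpha)^2$ for $k=2$. Thus both means of $\log L$ equal

$$\sum_{k\ge2}\frac1{2k}\Big(\frac{-\alpha}{1-\alpha}\Big)^k+O\Big(\frac{\alpha^2}j\Big)=\frac12\log(1-\alpha)+\frac{\alpha}{2(1-\alpha)}+O\Big(\frac j{t^2}\Big).$$

By Stirling's formula,

$$\log K_j=-\frac{t-j-1}2\log(1-\alpha)-\frac j2+O\Big(\frac j{t^2}\Big).$$

Combining these with (2.1) and (2.7), we get

$$\frac{N(j+1,t)}{N(j,t)}=2^{t-1}\Big(\frac8{\pi t}\Big)^{j/2}K_j\exp\Big(\frac j{2(t-j)}+O\Big(\frac j{t^2}\Big)\Big).$$

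Multiply over $j$ and use $N(1,t)=2^t$. □

PROOF OF THEOREM 2. Let $H$ be a tame partial Hadamard matrix with $j<n$ rows. Identify $\mathcal C$ with its image under $H^T$. On this set, the function $Y(\theta)=\sum_i(-\log\cos\theta_i-\theta_i^2/2)$ is convex. By (1.1) and (1.2),

$$p(H)=(1+O(t^{-20}))\,\frac12\Big(\frac8{\pi t}\Big)^{j/2}\mathbb E[e^{-Y(\theta)};\theta\in\mathcal C],\qquad\theta\sim N(0,P).$$

Gaussian tail bounds give $\mathbb P(\theta\notin\mathcal C)\le t^{-20}$. Put $\phi(z)=\log\mathbb E[e^{-zY}\mid\mathcal C]$. Then $\phi'(0)=-t\alpha^2/4+O(t\alpha^3)$.

For $z\in[0,1]$, apply Lemma A.1 with $\kappa=1$ to the tilted law. This law is even, and each $\theta_i$ is $\sqrt\alpha$-Lipschitz on the range of $P$. Hence

$$0\le\phi''(z)=\operatorname{Var}_zY\le C\sum_i\mathbb E_z\theta_i^6\le Ct\alpha^3.$$

So $\phi(1)=-j^2/(4t)+O(j^3/t^2)$. Use (2.7), which holds in this range too, and sum over $j$. □

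**3. The proof of Theorem 3.** We let the Gram matrix vary, add an external field, and maximize a penalized count. At the maximizer, the integral (1.1) can behave badly in only a few directions. Replacing one row at a time then shows that there are no such directions, and that the partial Hadamard matrices nearly attain the maximum.

Let $\beta=1/16$. Fix a smooth even function $U$ such that

- $U=-\log\cos$ on $[-\delta,\delta]$;
- $U\le-\log\cos$ on $[-2\delta,2\delta]$;
- $U=-\beta$ outside $[-2\delta,2\delta]$.

Put $C_0=\sup|U''|\ge1$. Let $c_0<1/2$ be a small constant depending only on $C_0$, chosen in the proof of Lemma 3.3. Define $\rho>0$ by $\rho^2=\delta^2c_0/2$.

Let $\Omega$ be the set of sign vectors whose entries have product $1$. For a $j\times t$ sign matrix $H$, put

$$\Psi(H)=\frac1{|\mathbb T|}\int_{\mathbb T}\prod_i\psi(\theta_i)\,d\lambda,\qquad \mathcal E(\lambda)=\sum_i\sin^2\theta_i.$$

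We have $|\cosh(v+\mathrm ix)|^2=\cos^2x+\sinh^2v\le\psi(x)^2\cosh2v$. So, if the rows of $H$ lie in $\Omega$, (1.1) gives

$$(3.1)\qquad \mathbb E[e^{\langle v,\varepsilon\rangle};H\varepsilon=g]\le e^{|v|^2}\Psi(H),\qquad v\in\mathbb R^t,\ g\in4\mathbb Z^j.$$

For such $H$, the condition $H\varepsilon\in4\mathbb Z^j$ is equivalent to $\varepsilon\in\Omega$.

Let $\nu_H$ be the probability measure on $\mathbb T$ with density proportional to $e^{-\beta\mathcal E}$. Let $D\subset\mathbb T$ be the set of points within distance $\rho/10$ of $\frac\pi2\mathbb Z^j$. It is a symmetric union of two balls.

For a positive semidefinite matrix $B$, call $H$ *$B$-regular* if

$$(3.2)\qquad \big||\theta|^2-t|\lambda|^2\big|+2C_0\sum_{i\in S}\theta_i^2\le\frac t2|\lambda|^2+\lambda^TB\lambda\quad\text{for all }\lambda\text{ and all }|S|\le c_0t,$$

and

$$(3.3)\qquad \nu_H(D)\ge1-t^{-30}.$$

The next two lemmas assume $t\ge C_*j\log t$. They are proved in Section 4.2.

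LEMMA 3.1. *The $j\times t$ sign matrices violating (3.3) are covered by sets $A_1,\dots,A_j$ with the following property. Whatever the other rows are, at most a proportion $e^{-ct}$ of the choices of row $r$ puts the matrix in $A_r$.*

LEMMA 3.2. *Let $B$ have rank $M$, with $\|B\|\le t^4$. Let $H$ be $B$-regular with rows in $\Omega$.*

(i) *There is a probability measure $\omega$ on $4\mathbb Z^j$, depending only on $B$ and $t$, such that*

$$\Psi(H)\le t^{C(M+1)}\sum_{|g|^2\le2\operatorname{tr}B+2(M+1)t}\omega(g)\,\mathbb P(H\varepsilon=g).$$

(ii) *If $B=0$, then $H$ is tame. In particular, $\Psi(H)\le2\,\mathbb P(H\varepsilon=0)$.*

Let $G$ range over the symmetric $n\times n$ matrices with entries in $4\mathbb Z$ and diagonal entries $t$. Let $V$ range over $\mathbb R^{n\times t}$. Define

$$Z(G,V)=2^{-nt}\sum_{H\in\Omega^n:\ HH^T=G}e^{\langle V,H\rangle},\qquad F(G,V)=\log Z(G,V)-2|V|^2-\frac{|G-tI|^2}t,$$

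$$q=q(G,V)=\frac{|V|^2}t+\frac{|G-tI|^2}{t^2}.$$

Since $Z\le e^{|V|^2/2}$, we have $F\le-tq$. So $F$ attains a maximum $F^*$. A matrix with equal rows shows that $F^*\ge-2n^2t$.

Call $(G,V)$ *nearly maximal* if $F(G,V)\ge F^*-2n$. Such a pair has $tq\le t^3$. Let $\mathbb P_{G,V}$ be the law on matrices with weights proportional to the terms of $Z(G,V)$. Let $B=B(G,V)$ be obtained from

$$64C_0\big(VV^T+(G-tI)^2/t\big)$$

by setting to zero all eigenvalues that are at most $t/4$. Then

$$(3.4)\qquad \operatorname{tr}B\le64C_0tq\le t^4,\qquad\operatorname{rank}B\le256C_0q.$$

Write $H_{-r}$ for $H$ without row $r$, and $B_{-r}$ for $B$ without row and column $r$. Let $v_r$ be row $r$ of $V$, and let $g_r$ be the off-diagonal part of row $r$ of $G$. Let $Z_r(g,v)$ be the value of $Z$ when $(g_r,v_r)$ is replaced by $(g,v)$, keeping $G$ symmetric. Then

$$(3.5)\qquad Z_r(g,v)=\int\mathbb E[e^{\langle v,\varepsilon\rangle};H_{-r}\varepsilon=g]\,d\mathfrak m_r(H_{-r}),$$

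where the finite measure $\mathfrak m_r$ on $\Omega^{n-1}$ does not depend on $(g,v)$. The part of the penalty in $F$ that involves $(g,v)$ is $2|v|^2+2|g|^2/t$.

LEMMA 3.3. *Let $(G,V)$ be nearly maximal. With $\mathbb P_{G,V}$-probability at least $1-e^{-ct}$, the matrix $H$ is $B$-regular and every $H_{-r}$ is $B_{-r}$-regular.*

PROOF. Let $\lambda,u$ be unit vectors. Comparing $V$ with $V+s\lambda u^T$ gives

$$\mathbb E_{G,V}\exp\big(s\lambda^T(H-4V)u\big)\le e^{2n+2s^2}.$$

Thus $\lambda^T(H-4V)u$ exceeds $x>0$ with probability at most $e^{2n-x^2/8}$.

Take a union bound over all column sets $S$ of size $\lfloor c_0t\rfloor$, and over $\frac14$-nets of the unit spheres of $\mathbb R^n$ and $\mathbb R^S$. There are at most $9^n(9e/c_0)^{c_0t}$ choices. If $c_0$ is small enough, then with probability $1-e^{-ct}$ every submatrix of $H-4V$ with at most $c_0t$ columns has squared operator norm at most $t/(32C_0)$. On this event, for all $\lambda$ and $|S|\le c_0t$,

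$$2C_0\sum_{i\in S}\theta_i^2\le\frac t8|\lambda|^2+64C_0|V^T\lambda|^2.$$

Also,

$$\big||\theta|^2-t|\lambda|^2\big|=|\lambda^T(G-tI)\lambda|\le\frac t8|\lambda|^2+\frac2t|(G-tI)\lambda|^2.$$

Adding these proves (3.2) for $H$. Taking $\lambda_r=0$ proves it for $H_{-r}$.

We turn to (3.3). For any $H_{-r}$, Markov's inequality shows that, with probability at least $1/4$, both $\varepsilon\in\Omega$ and $|H_{-r}\varepsilon|^2\le4nt$. There are at most $t^n$ possible values of $H_{-r}\varepsilon$ in $4\mathbb Z^{n-1}$. So some $g$ satisfies

$$Z_r(g,0)e^{-2|g|^2/t}\ge\tfrac14t^{-n}e^{-8n}|\mathfrak m_r|,$$

where $|\mathfrak m_r|$ is the total mass. Near maximality then gives $Z(G,V)\ge t^{-2n}e^{2|v_r|^2}|\mathfrak m_r|$.

Suppose a set $A$ contains at most a proportion $e^{-ct}$ of the choices of row $r$, whatever the other rows are. By the Cauchy–Schwarz inequality,

$$\mathbb P_{G,V}(A)\le\frac{|\mathfrak m_r|\,e^{|v_r|^2}e^{-ct/2}}{Z(G,V)}\le t^{2n}e^{-ct/2}\le e^{-ct/4}.$$

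Apply this to the sets given by Lemma 3.1, for $H$ and for each of its $n$ submatrices with one row deleted. There are at most $n^2$ such sets. □

PROOF OF THEOREM 3. Let $(G,V)$ maximize $F$, and fix $r$. Let $\mathcal R$ be the event that $H_{-r}$ is $B_{-r}$-regular. By Lemma 3.3, (3.1) and (3.5),

$$(3.6)\qquad Z(G,V)\le2e^{|v_r|^2}\int_{\mathcal R}\Psi(H_{-r})\,d\mathfrak m_r.$$

By Lemma 3.2(i) and (3.4), the right side is at most

$$e^{|v_r|^2}t^{C(q+1)}\max_{|g|^2\le C(q+1)t}Z_r(g,0).$$

On the other hand, maximality gives

$$Z_r(g,0)\le Z(G,V)\exp\big(2|g|^2/t-2|v_r|^2-2|g_r|^2/t\big).$$

Therefore $|v_r|^2+2|g_r|^2/t\le C(q+1)\log t$. Summing over $r$, we obtain

$$tq\le Cn(q+1)\log t.$$

If $C_*$ is large, this forces $256C_0q<1$. So $B=0$ by (3.4).

Now replace $(g_r,v_r)$ by $(0,0)$ for $r=1,\dots,n$ in turn. This never increases $q$, so $B$ remains zero. As long as the current pair is nearly maximal, (3.6) holds for it, and Lemma 3.2(ii) gives

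$$Z(G,V)\le4e^{|v_r|^2}Z_r(0,0).$$

Each step thus lowers $F$ by at most $\log4<2$. By induction, all the pairs are nearly maximal, including the last one, which is $(tI,0)$.

In particular $Z(tI,0)>0$. The law $\mathbb P_{tI,0}$ is uniform on the partial Hadamard matrices with rows in $\Omega$. For this law, the theorem follows from Lemmas 3.3 and 3.2(ii). Changing the sign of the first column maps these matrices bijectively onto the remaining partial Hadamard matrices, and it preserves tameness. □

**4. Technical lemmas.** Four statements remain to be proved. We group them by the section in which they were used.

4.1. *The proofs of lemmas used in Section 2.*

PROOF OF LEMMA 2.1. *Step 1: a Gaussian reference measure.* Write $\theta=\sqrt{1-\alpha}\,x$, with $x$ in the range of $P$. Let $f_0$ and $f_1$ be the even and odd parts of the function

$$f(u)=\sqrt{1-\alpha}\,\exp\Big(\frac{\alpha+u^2}2+\mathrm i\sqrt{1-\alpha}\,u\Big).$$

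Put $\ell=\sqrt\alpha\log t$. The box $|x|_\infty\le\ell$ corresponds to a subset of $\mathcal C$. By Lemma A.1, it carries all but a proportion $e^{-c\log^2t}$ of $\int_{\mathcal C}\prod\cos\theta_i$. We use (1.1), (1.2) and the bound $|\sin|\le\sqrt2\,\psi$, and change variables. With $x\sim N(0,P)$, this gives

$$L(H)=(1+O(t^{-19}))\,\mathbb E\Big[\prod_if_0(x_i);|x|_\infty\le\ell\Big].$$

Likewise, up to $O(t^{-19})$, $m_S(H)$ is the mean of $\prod_{a\in S}(f_1/f_0)(x_a)$ under the corresponding weighted law.

Let ${:}u^d{:}=\mathbb E(u+\mathrm i\sqrt\alpha N)^d$, where $N$ is standard normal. A Gaussian integral shows that

$$f(u)=\sum_d\frac{b_d}{d!}\,{:}u^d{:},\qquad\text{where}\quad\sum_d\frac{b_d}{d!}u^d=\exp\Big(\frac{u^2}{2(1-\alpha)}+\frac{\mathrm iu}{\sqrt{1-\alpha}}\Big).$$

In particular,

$$b_0=1,\qquad b_1^2=-(1-\alpha)^{-1},\qquad b_2=0,\qquad b_4=-2(1-\alpha)^{-2}.$$

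For $|u|\le\ell$, the terms with $d>d_0:=\lceil50/\eta\rceil$ sum to $O(\ell^{d_0+1})=O(t^{-20})$.

Fix a smooth even function $\chi$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Define

$$w(u)=\chi(u/\ell)\sum_{\substack{4\le d\le d_0\\ d\text{ even}}}\frac{b_d}{d!}\,{:}u^d{:},\qquad s(u)=\chi(u/\ell)\sum_{\substack{d\le d_0\\ d\text{ odd}}}\frac{b_d}{d!}\,{:}u^d{:}.$$

For $z\in[0,1]$, put

$$\mathcal L(z)=\mathbb E\prod_i(1+zw(x_i)),\qquad \mathcal M(z)=\frac1{\mathcal L(z)}\,\mathbb E\prod_{a\in S}s(x_a)\prod_{i\notin S}(1+zw(x_i)).$$

Let $\langle\cdot\rangle_z$ be the mean under $N(0,P)$ reweighted by $\prod(1+zw(x_i))$. Since $(\log(1+zw))''=o(1)$, Lemma A.1 applies to this law with $\kappa=1/2$. So it too gives mass at most $e^{-c\log^2t}$ to the complement of the box. It follows that

$$\log L(H)=\log\mathcal L(1)+O(t^{-15}),\qquad m_S(H)=\mathcal M(1)+O(t^{-15}).$$

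*Step 2: Taylor expansion in $z$.* We have

$$(\log\mathcal L)'(z)=\sum_a\Big\langle\frac{w(x_a)}{1+zw(x_a)}\Big\rangle_z,\qquad \mathcal M(z)=\Big\langle\prod_{a\in S}\frac{s(x_a)}{1+zw(x_a)}\Big\rangle_z.$$

We claim that each bracket differs from its Taylor polynomial at $0$, of any fixed degree $m$, by $O(t\alpha^{m+1})$. This allows us to replace $\log\mathcal L(1)$ and $\mathcal M(1)$ by their Taylor polynomials of degree $k_0$, with error $O(t^{-15})$.

Put $y=x/\sqrt\alpha$, $\zeta=\alpha z$ and $\tilde w(u)=\alpha^{-2}w(\sqrt\alpha u)$. Let

$$h(\zeta,u)=\frac{\tilde w'(u)}{1+\alpha\zeta\tilde w(u)}.$$

This function is odd in $u$. It and each of its derivatives are uniformly bounded by $t^{o(1)}$. The same bounds hold for the functions inside the brackets, viewed as functions of $(\zeta,y)$.

Let $W$ be a two-sided Brownian motion in $\mathbb R^t$, and put

$$y_0(\tau)=\sqrt{2/\alpha}\int_{-\infty}^\tau e^{\sigma-\tau}P\,dW_\sigma,\qquad(\mathcal T\phi)(\tau)=\int_{-\infty}^\tau e^{\sigma-\tau}P\phi(\sigma)\,d\sigma.$$

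With $h$ acting coordinatewise, consider the equation

$$(4.1)\qquad y=y_0+\zeta\,\mathcal Th(\zeta,y).$$

The function $\zeta h$ is bounded and $\frac12$-Lipschitz, so (4.1) has a unique solution. This solution is the stationary Langevin diffusion of the reweighted law. Thus $\sqrt\alpha\,y(0)$ has the law that defines $\langle\cdot\rangle_z$.

Solve (4.1) formally as $\sum_k\zeta^ky_k$. Then $y_{k+1}=\mathcal Th_k$, where $h_k$ is the coefficient of $\zeta^k$ in $h(\zeta,\sum\zeta^ly_l)$. Coordinatewise, $h_k$ is a polynomial in $y_1,\dots,y_k$ whose coefficients are derivatives of $h$ at $(0,y_0)$. Each $y_k$ is stationary, is odd in $W$, and lies in the range of $P$.

Let $a_k(\tau)$ be the operator norm of the derivative of $\sqrt\alpha\,y_k(\tau)$ with respect to $W$, from the Cameron–Martin space to $\mathbb R^t$. We show by induction that every fixed moment of $a_k$ and of $|y_k|_\infty$ is at most $t^{o(1)}$. For $k=0$, we have $a_0\le1$, and the coordinates of $y_0$ are standard normal. The chain rule gives

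$$a_{k+1}(\tau)\le t^{o(1)}\int_{-\infty}^\tau e^{\sigma-\tau}\Big(1+\max_{l\le k}|y_l(\sigma)|_\infty\Big)^k\max_{l\le k}a_l(\sigma)\,d\sigma,$$

which bounds the moments of $a_{k+1}$.

The $i$th coordinate of $y_{k+1}$ is $\langle Pe_i,y_{k+1}\rangle$, and $|Pe_i|=\sqrt\alpha$. So its gradient has norm at most $a_{k+1}$. Its mean is zero by oddness. By Lemma A.3(ii), all its moments are at most $t^{o(1)}$. Taking the maximum over $i$ costs a factor $t^{1/p}$ in $L^p$, and $p$ is arbitrary. This completes the induction.

By Taylor's formula, $\tilde y=\sum_{k\le m}\zeta^ky_k$ satisfies (4.1) up to an error of $L^2$ norm at most $t^{1/2+o(1)}\zeta^{m+1}$. By stationarity and contraction, $y(0)-\tilde y(0)$ obeys the same bound. Substitute $\tilde y(0)$ into a bracket and expand once more. The bracket equals a polynomial of degree $m$ in $\zeta$ plus $O(t\zeta^{m+1})$, uniformly for $0\le\zeta\le\alpha$. That polynomial must be the Taylor polynomial, and the claim follows.

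*Step 3: the coefficients.* Each Taylor coefficient in question is a polynomial in Gaussian expectations that involve boundedly many coordinates. Removing the cutoff $\chi$ changes it by at most $t^Ce^{-c\log^2t}$.

Without the cutoff, Lemma A.3(i) writes $\mathcal L(z)$ as a sum over loopless multigraphs on sets of columns, with all degrees $d_v$ even and in $[4,d_0]$. A multigraph with multiplicities $n_{uv}$ has weight

$$\prod_v(zb_{d_v})\prod_{u<v}\frac{Q_{uv}^{n_{uv}}}{n_{uv}!}.$$

The numerator of $\mathcal M$ has the same form, except that the vertices of $S$ have odd degree and carry no factor $z$.

Treat the $Q_{uv}$ as indeterminates, and expand $\log\mathcal L$ and $\mathcal M$ to order $z^{k_0}$. Each monomial is a superposition of such multigraphs, so it satisfies the degree conditions of a diagram. Only finitely many isomorphism types occur. The coefficient of a monomial is bounded and is determined by its type, $\alpha$ and $\eta$.

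To check connectivity, set to zero all variables not occurring in a given monomial. Both $\mathcal L$ and the numerator of $\mathcal M$ then factor over its components. So the monomial does not appear in $\log\mathcal L$ if it is disconnected. It does not appear in $\mathcal M$ if one of its components misses $S$.

The single edge has coefficient $b_1^2$, which is (i). A connected $4$-regular multigraph is not a superposition of two nonempty multigraphs of minimum degree $4$. If it has $k\le k_0$ vertices, its coefficient in $\log\mathcal L$ is therefore $z^kb_4^k/\prod n_{uv}!$. A doubled $k$-cycle is counted $2k$ times in $Q(\gamma)$ if $k\ge3$, and twice if $k=2$. The coefficients are thus $(b_4/2)^k/(2k)$ and $b_4^2/48$, which is (ii). □

PROOF OF LEMMA 2.2. Let the roots be $a,b$, and put $\kappa=\max|Q_{uv}|\le1$. By Möbius inversion, $Q(\gamma)$ is a fixed integer combination of sums over *all* labelings of the inner vertices of quotients of $\gamma$, in which the two roots stay distinct. Quotients with loops contribute zero, and the others are again connected diagrams. So it suffices to bound an unrestricted sum by $\kappa$.

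Every nonempty set of inner vertices is left by an even, positive number of edges. We distinguish two cases.

*Case 1: this number is always at least $4$.* If there are no inner vertices, the bound is clear. Otherwise let there be $k$ of them, and merge the two roots. The resulting graph is $4$-edge-connected, so by Lemma A.4 it has two edge-disjoint spanning trees. These use $2k$ edges, and the graph has at least $2k+2$.

Bound the product over the unused edges by $\kappa$, and separate the two trees by the Cauchy–Schwarz inequality. For each tree, the sum of $\prod Q_{uv}^2$ is at most $1$. This follows by removing leaves one at a time, since $\sum_vQ_{uv}^2\le1$.

*Case 2: some set is left by exactly two edges.* Take a minimal such set $A$. Define $T_{uv}$ as the sum of the product over the edges inside $A$, taken over the labelings of $A$ in which the inner ends of the two leaving edges have labels $u$ and $v$. We claim that $\|T\|\le\kappa$.

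Attach the two leaving edges to a new vertex $o$. By minimality, every nonempty proper subset of $A$ is left by at least four edges. A partition of $A\cup\{o\}$ into $p$ classes therefore has at least $2$ crossing edges if $p=2$, and at least $2p-1$ if $p\ge3$. By Lemma A.4 there are two edge-disjoint spanning trees, and each uses one edge at $o$. The graph has at least $2|A|+1$ edges, so some edge inside $A$ is unused.

Put the coordinates of unit vectors $x,y$ as weights on the two edges at $o$. The argument of Case 1 gives $|x^TTy|\le\kappa$, as claimed.

Now replace $A$ and its two leaving edges by a single edge, possibly a loop, carrying the matrix $QTQ$. The new graph is connected and only $a,b$ have odd degree. So it has an Euler trail from $a$ to $b$.

The sum over labelings is a sum over index sequences along this trail, with certain pairs of indices required to be equal. Impose each equality $u=v$ by a factor $\mathbb E\sigma_u\sigma_v$, using a fresh uniform sign vector $\sigma$ each time. The sum becomes the expected $(a,b)$ entry of a product of diagonal sign matrices, copies of $Q$, and one copy of $QTQ$ or its transpose. Its absolute value is at most $\|T\|\le\kappa$. □

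4.2. *The proofs of lemmas used in Section 3.*

PROOF OF LEMMA 3.1. For $j=1$ we have $\mathcal E=t\sin^2\lambda$, and (3.3) always holds. Let $j\ge2$, and lift $\nu_H$ to $(\mathbb R/\pi\mathbb Z)^j$. Fix $H_{-r}$, and call row $r$ $\varepsilon$. Let $\langle\cdot\rangle$ be the mean under $\nu_{H_{-r}}$, with field $\theta'$, and put $z_i=\sin2\theta_i'$. For $a\in\mathbb R^t$, define

$$R(a)=\frac{\int\exp(-\beta\sum\sin^2(\theta_i'+a_i))}{\int\exp(-\beta\sum\sin^2\theta_i')}=\Big\langle\exp\Big(-\beta\sum_i\sin^2a_i\cos2\theta'_i-\frac\beta2\sum_iz_i\sin2a_i\Big)\Big\rangle,$$

where the integrals use normalized Haar measure.

The function $e^{-\beta\sin^2x}$ has nonnegative Fourier coefficients. So $R$ is positive definite, and $R\le1$. Given $y$ with $|y|_\infty\le1/32$, choose $|a_i|\le\pi/4$ such that $-\frac\beta2\sin2a_i=y_i$. Since $\sin^2a_i\le\frac12\sin^22a_i$, the bound $R\le1$ gives

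$$(4.6)\qquad \langle e^{y\cdot z}\rangle\le e^{32|y|^2},\qquad|y|_\infty\le1/32.$$

Under $\nu_H$, the density of $\lambda_r$ at $s$ is proportional to $R(s\varepsilon)$, and it is $\pi/2$-periodic. By Jensen's inequality and symmetry, $R(s\varepsilon)\ge e^{-\beta ts^2}$. So its integral over $[-\pi/4,\pi/4]$ is at least $t^{-1/2}$.

For $0<|s|\le\pi/4$, write $R(s\varepsilon)=R_1+R_2$. If $|s|\le1/10$, let $R_1$ be the contribution of the region $\sum\cos2\theta_i'\ge t/2$. Otherwise let $R_1=0$.

We first bound $R_2$. Suppose $|s|>1/10$. Then for each $i$, one of $\theta_i'\pm s$ is at distance at least $1/10$ from $\pi\mathbb Z$. Suppose instead that $|s|\le1/10$ and $\sum\cos2\theta'_i<t/2$. Then $\sum\sin^2(\theta_i'+s\varepsilon_i)\ge(\frac12-\frac1{10})^2t$. In both cases, the integrand in the numerator has mean at most $e^{-ct}$ over $\varepsilon$. The denominator is at least $t^{-2j}$, as one sees from the cube $|\lambda|_\infty\le1/(j\sqrt t)$. Hence $\mathbb E_\varepsilon R_2\le e^{-ct}$.

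Next we bound $R_1$. Put $b=\frac\beta2\sin2s$, $u=b^2/2$ and $m=\lfloor1/(512u)\rfloor$. Then $u\le\frac12\beta^2\sin^2s$ and $m\sin^2s\ge1/2$. With independent copies $z^1,\dots,z^m$ of $z$,

$$R_1\le e^{-\frac12\beta t\sin^2s}\langle e^{-b\,\varepsilon\cdot z}\rangle,\qquad \mathbb E_\varepsilon\langle e^{-b\,\varepsilon\cdot z}\rangle^m\le\big\langle e^{u|z^1+\dots+z^m|^2}\big\rangle.$$

If $|x|_\infty\le m$ and $0\le u'\le2u$, then (4.6) gives

$$\langle e^{u'|x+z|^2}\rangle\le\exp\big(2ut+(u'+512u^2)|x|^2\big).$$

Integrate out the copies one at a time. The coefficient $u'$ stays at most $u+512mu^2\le2u$, so the $m$th moment above is at most $e^{2mut}$. Thus the $L^m$ norm of $R_1$ is at most $\exp(-\frac7{16}\beta t\sin^2s)$, and

$$\mathbb P_\varepsilon\big(R_1>e^{-\frac14\beta t\sin^2s}\big)\le e^{-\frac3{16}m\beta t\sin^2s}\le e^{-ct}.$$

Let $s_0=\rho/(10\sqrt j)$, and recall that $R_1\le1$. By Fubini's theorem and Markov's inequality, all but a proportion $e^{-ct}$ of the vectors $\varepsilon$ satisfy

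$$\int_{s_0\le|s|\le\pi/4}R(s\varepsilon)\,ds\le Ce^{-ct/j}\le t^{-32}.$$

Let $A_r$ be the set of matrices for which this fails. Outside $\bigcup A_r$, with $\nu_H$-probability at least $1-t^{-30}$, every coordinate of $\lambda$ is within $s_0$ of $\frac\pi2\mathbb Z$. Such a point lies in $D$. □

PROOF OF LEMMA 3.2. *Step 1: convexity near the origin.* Put

$$\Phi(\lambda)=\sum_iU(\theta_i)+\tfrac12\lambda^TB\lambda,\qquad\mathcal N=\{|\lambda|\le\rho,\ \lambda^TB\lambda\le\rho^2t/2\},\qquad J=\int_{\mathcal N}e^{-\Phi}.$$

On $\mathcal N$, (3.2) gives $|\theta|^2\le2\rho^2t=\delta^2c_0t$. So at most $c_0t$ coordinates have $|\theta_i|>\delta$. We have $U''\ge-C_0$ at these coordinates and $U''\ge1$ at the others. By (3.2) again, $\nabla^2\Phi\ge\frac t2I$ on $\mathcal N$. Since $U\le\sin^2$,

$$(4.7)\qquad \tfrac t4|\lambda|^2\le\Phi(\lambda)\le\mathcal E(\lambda)+\tfrac12\lambda^TB\lambda,\qquad\lambda\in\mathcal N.$$

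By Lemma A.1, the even density $e^{-\Phi}/J$ on $\mathcal N$ satisfies

$$(4.8)\qquad \mathbb E|\lambda|^2\le2j/t,\qquad\mathbb P(|\theta|_\infty>\delta)\le2te^{-\delta^2t/(4j)}\le t^{-30}.$$

These bounds persist if a positive multiple of $|\lambda|^2$ is added to $\Phi$. A cube of side $t^{-3}$ shows that $J\ge t^{-Cj}$. So any error of size $e^{-ct}$ is at most $t^{-30}e^{-(M+1)}J$, once $C_*$ is large.

*Step 2: the rest of the torus.* For all real $a,d$,

$$(4.9)\qquad \psi(a+d)\psi(a-d)\le\exp(-2U(d)-2\beta\sin^2a).$$

If $|d|>1/10$, the right side is at least $1$. Otherwise, assume by periodicity that $|a|\le\pi/2$. For $|a|\le1/2$, the left side is $\cos^2d-\sin^2a\le\cos^2d\;e^{-\sin^2a}$. For $|a|>1/2$, it is at most $\cos^2(0.4)<e^{-1/8}\cos^2(0.1)$. This proves (4.9). In particular, $\psi\le e^{-U}$.

Put

$$\mathcal P=\{\lambda\in\mathbb T:\mathcal E(\lambda)\le\rho^2t/2000\},\qquad\mathcal K=\{|\lambda|\le\rho,\ \lambda^TB\lambda\le1\}\subset\mathcal N.$$

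Since $\prod\psi(\theta_i)\le e^{-\mathcal E/4}$, the integral of this product over $\mathbb T\setminus\mathcal P$ is at most $e^{-ct}$.

Choose a maximal set $\mathcal Z\subset\mathcal P$, containing $0$, in which no difference of distinct points lies in $\mathcal K+\Lambda$. The cells $\mathcal P\cap(z+\mathcal K)$, $z\in\mathcal Z$, cover $\mathcal P$. The function $\sqrt{\mathcal E}$ is subadditive, so $\mathcal E(\lambda-z)\le\rho^2t/500$ on the cell of $z$. By (4.7), this cell lies in the ball of radius $\rho/10$ around $z$. Let $y_z$ minimize $\mathcal E$ on that ball.

Lift the cell to $\mathbb R^j$, and take $\lambda,\lambda'$ in it. Their midpoint lies in the ball, and $(\lambda-\lambda')/2\in\mathcal K$. By (4.9),

$$\Big(\prod_i\psi(\theta_i(\lambda))\psi(\theta_i(\lambda'))\Big)^{1/2}\le2e^{-\beta\mathcal E(y_z)}e^{-\Phi((\lambda-\lambda')/2)}.$$

Apply Lemma A.2 to the integrand restricted to the cell and to its reflection. It shows that the integral over the cell is at most $2Je^{-\beta\mathcal E(y_z)}$.

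To sum over the cells, note that $\mathcal E(y+\lambda)+\mathcal E(y-\lambda)\le2\mathcal E(y)+2\mathcal E(\lambda)$. As $D$ is symmetric, the arithmetic–geometric mean inequality gives

$$\nu_H(y+D)\ge e^{-\beta\mathcal E(y)}\nu_H(D)\ge\tfrac12e^{-\beta\mathcal E(y)}.$$

So the integral over the cell of $z$ is at most $4J\,\nu_H(y_z+D)$.

Consider the points of $\mathcal Z$ within distance $\rho/5$ of a given point. Their images under $B^{1/2}$ are $1$-separated and lie in an $M$-dimensional ball of radius $\rho t^2/5$. There are at most $t^{2M}$ of them. Hence the sets $y_z+D$ cover each point at most $2t^{2M}$ times, and

$$(4.10)\qquad |\mathbb T|\,\Psi(H)\le e^{-ct}+8t^{2M}J\le t^{3(M+1)}J.$$

*Step 3: proof of* (ii). Let $B=0$ and $z\ne0$. Then $y_z$ is at distance at least $9\rho/10$ from $\Lambda$. It is also at distance more than $\rho/5$ from $\frac\pi2\mathbb Z^j\setminus\Lambda$. Indeed, within that distance (3.2) gives $\mathcal E\ge t-\frac32t(\rho/5)^2$, whereas $y_z\in\mathcal P$.

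So $y_z+D$ misses $D$. By (3.3), the cells with $z\neq0$ contribute at most $8t^{-30}J$ in total. The cell of $0$ lies in $\mathcal N$, and $\mathcal N\setminus\mathcal C$ contributes at most $t^{-30}J$ by (4.8). Finally, $\int_{\mathcal C}\prod\cos\theta_i\ge J/2$. This proves (1.2). The bound on $\Psi$ then follows from (1.1).

*Step 4: proof of* (i). For a large absolute constant $C_1$, put

$$\sigma^2=C_1(M+1)\log t,\qquad B'=B+\sigma^2I,\qquad\tau=\operatorname{tr}B'.$$

If $C_*\ge C_1$, then $\tau\le\operatorname{tr}B+(M+1)t$. Summing coordinate by coordinate gives

$$(4.11)\qquad \sup_\lambda\sum_{x\in\frac\pi2\mathbb Z^j}e^{-\sigma^2|\lambda+x|^2/8}\le2.$$

Let $\omega(g)$ be proportional to $\exp(-\frac12g^TB'^{-1}g)$ on $4\mathbb Z^j$. We take the Fourier transform of $(1-|g|^2/2\tau)\exp(-\frac12g^TB'^{-1}g)$, use $1_\Omega=\frac12(1+\prod\varepsilon_i)$, and evaluate the normalizing constant of $\omega$ by Poisson summation. The result is

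$$(4.12)\qquad \sum_g\omega(g)\Big(1-\frac{|g|^2}{2\tau}\Big)\mathbb P(H\varepsilon=g)=\frac1{2\Theta|\mathbb T|}\int_{\mathbb R^j}k(\lambda)\Big(\prod_i\cos\theta_i+\prod_i\sin\theta_i\Big)d\lambda,$$

where

$$k(\lambda)=\Big(1+\frac{|B'\lambda|^2}\tau\Big)e^{-\lambda^TB'\lambda/2},\qquad\Theta=\sum_{x\in\frac\pi2\mathbb Z^j}e^{-x^TB'x/2}\in[1,2].$$

Note that $|B'\lambda|^2/\tau\le2t^4|\lambda|^2$. Put $J'=\int_{\mathcal N}e^{-\Phi-\sigma^2|\lambda|^2/2}$. By Jensen's inequality and (4.8), $J'\ge e^{-(M+1)}J$. We split the integral in (4.12) into four regions.

- On $\mathcal N\cap\{|\theta|_\infty\le\delta\}$, the integrand is at least $\frac12e^{-\Phi-\sigma^2|\lambda|^2/2}$. This region contributes at least $J'/4$.
- On the rest of $\mathcal N$, we have $|\prod\cos\theta_i|\le e^{-\sum U(\theta_i)}$ and $|\prod\sin\theta_i|\le\delta^{t/2}$. By (4.8), the contribution is $O(t^{-20}J')$.
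- On $\{|\lambda|\le\rho\}\setminus\mathcal N$, we have $k\le e^{-ct}$. The contribution is again $O(t^{-20}J')$.
- For $|\lambda|>\rho$, we have $k\le t^5e^{-\sigma^2\rho^2/4}e^{-\sigma^2|\lambda|^2/8}$. The functions $|\prod\cos\theta_i|$ and $|\prod\sin\theta_i|$ are translates of each other on $\mathbb T$. By (4.10) and (4.11), the contribution is at most $4t^{5+3(M+1)}e^{-\sigma^2\rho^2/4}J$ in absolute value. This is at most $J'/16$ if $C_1$ is large.

The integral is therefore at least $J'/8$. By (4.10), the right side of (4.12) is at least $t^{-C(M+1)}\Psi(H)$. On the left side, the factor $1-|g|^2/2\tau$ is at most $1$, and it is negative for $|g|^2>2\tau$. This proves (i). □

## APPENDIX

The first result combines the Brascamp–Lieb inequality [2] with Gaussian concentration; see [11].

LEMMA A.1. *Let a probability density be proportional to $e^{-\Phi}$ on a convex subset of a Euclidean space, with $\nabla^2\Phi\ge\kappa I$ there for some $\kappa>0$. Then $\operatorname{Var}f\le\kappa^{-1}\mathbb E|\nabla f|^2$. If $f$ is $1$-Lipschitz, then $\mathbb P(|f-\mathbb Ef|\ge x)\le2e^{-\kappa x^2/2}$ for $x>0$.*

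Next is the Prékopa–Leindler inequality; see [2].

LEMMA A.2. *Let $f,g,h$ be nonnegative measurable functions on $\mathbb R^j$ with $h(\frac{x+y}2)^2\ge f(x)g(y)$ for all $x,y$. Then $(\int h)^2\ge\int f\int g$.*

Part (i) below is Wick's formula [8], and part (ii) is the $L^p$ Gaussian Poincaré inequality [15].

LEMMA A.3. (i) *Let $x_1,\dots,x_k$ be centered and jointly Gaussian with variance $\alpha$. Then*

$$\mathbb E\prod_v\frac{{:}x_v^{d_v}{:}}{d_v!}=\sum\prod_{u<v}\frac{(\mathbb Ex_ux_v)^{n_{uv}}}{n_{uv}!},$$

*where the sum is over the loopless multigraphs $(n_{uv})$ with degrees $d_v$.*

(ii) *For $p\ge2$ and a Sobolev functional $f$ on Wiener space, $\|f-\mathbb Ef\|_{L^p}\le C_p\big\||\nabla f|\big\|_{L^p}$, where $C_p$ depends only on $p$.*

The last result is the theorem of Nash-Williams [13] and Tutte [17].

LEMMA A.4. *A finite multigraph has two edge-disjoint spanning trees if and only if every partition of its vertices into $p$ classes has at least $2(p-1)$ edges joining different classes.*
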